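\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\sN}{\mathcal N}
\newcommand{\sH}{\mathcal H}
\newcommand{\sM}{\mathcal M}
\newcommand{\sB}{\mathcal B}
\newcommand{\sA}{\mathcal A}
\newcommand{\sO}{\mathcal O}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[The ENP inequality on Lipschitz domains]{The Enhanced Neumann P\'olya Inequality on Lipschitz Domains and the Removal of Sets of Small Perimeter}
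\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every bounded Lipschitz domain in $\R^n$, $n\ge2$, the Neumann counting function eventually exceeds the Weyl term by a multiple of the boundary term. Thus P\'olya's inequality can fail for only finitely many Neumann eigenvalues. The estimate survives the removal of any compact set of small perimeter. It follows that, for Lipschitz domains, the Enhanced Neumann P\'olya inequality is equivalent to the strict P\'olya inequality and is stable under such removals. It holds for all Lipschitz tiling domains and all simply connected planar Lipschitz domains. We also improve Kr\"oger's constant for arbitrary domains.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Geometric removal of sets of small perimeter}
Let $\Omega\subset\R^n$ be bounded and open, with $n\ge2$. Let $\sN_\Omega(\lambda)$ be the supremum of the dimensions of the subspaces of $H^1(\Omega)$ on which $\int_\Omega|\nabla u|^2-\lambda|u|^2$ is negative definite. When the Neumann spectrum is discrete, this is the number of eigenvalues below $\lambda$. Write
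\[
W_\Omega(\lambda)=L_{0,n}|\Omega|\lambda^{\frac n2},\qquad L_{0,n}=(2\pi)^{-n}\omega_n,
\]
where $\omega_n$ is the volume of the unit ball. The Neumann part of P\'olya's conjecture \cite{Pol54} states that $\sN_\Omega(\lambda)\ge W_\Omega(\lambda)$ for all $\lambda>0$. We speak of the \emph{strict P\'olya inequality} if $\sN_\Omega(\lambda)>W_\Omega(\lambda)$ for all $\lambda>0$. He, Jiang, Lin and Wang \cite{HJLW} introduced a quantitative version.

\begin{definition*}
$\Omega$ satisfies the \emph{Enhanced Neumann P\'olya (ENP) inequality} if there are $C_1,C_2>0$ with
\[
\sN_\Omega(\lambda)\ge W_\Omega(\lambda)+\max\bigl(C_1\lambda^{\frac{n-1}2},C_2\bigr),\qquad\forall\lambda>0.
\]
\end{definition*}

They showed that this inequality persists when a sufficiently small copy of a fixed smooth domain is removed \cite[Theorem 1.1]{HJLW}. They also obtained P\'olya's inequality after removing $M$ small cubes, under smallness conditions that depend on $M$ \cite[Theorem 1.2]{HJLW}. Our first theorem needs only a bound on the De Giorgi perimeter of the removed set.

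\begin{theorem}\label{removal}
Let $\Omega\subset\R^n$ be a bounded Lipschitz domain satisfying the strict P\'olya inequality. There is $\varepsilon_0>0$ such that, for every compact $K\subset\overline\Omega$ with $\Per(K)\le\varepsilon_0$, the set $\Omega\setminus K$ satisfies the ENP inequality, with constants independent of $K$.
\end{theorem}

For Lipschitz $\Omega$ this contains both results just quoted. The set $K$ may be irregular, may have infinitely many components, and may touch $\partial\Omega$. The hypothesis on $\Omega$ is necessary, as $K=\emptyset$ shows. The main step is the following theorem, which has no spectral hypothesis.

\begin{theorem}\label{high}
There is $c_n>0$, depending only on $n$, with the following property. For every bounded Lipschitz domain $\Omega\subset\R^n$ there are $\lambda_0,\varepsilon_0>0$ such that
\[
\sN_{\Omega\setminus K}(\lambda)\ge W_{\Omega\setminus K}(\lambda)+c_n|\partial\Omega|\,\lambda^{\frac{n-1}2}
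\]
for all $\lambda>\lambda_0$ and all compact $K\subset\overline\Omega$ with $\Per(K)\le\varepsilon_0$. In particular, all but finitely many Neumann eigenvalues of $\Omega$ satisfy P\'olya's inequality.
\end{theorem}

For $K=\emptyset$, such a bound was known for smooth domains \cite{SF10} and for polyhedra \cite{Vas86}, by microlocal methods. On general Lipschitz domains, Frank and Larson \cite{FL25} obtained the boundary term for Riesz means of positive order. For the counting function itself, the best general remainder known to us is Courant's $O(\lambda^{\frac{n-1}2}\log\lambda)$ \cite{Cou20,NS05}, which is larger than the boundary term. The closest result is the recent theorem of Tang and Wang \cite[Theorem 1.1]{TWN}: \emph{every bounded simply connected planar Lipschitz domain satisfies the strict P\'olya inequality}. The surplus they prove on Lipschitz domains is positive but bounded. See also \cite{TWD} for the Dirichlet problem and \cite{Bau26} for planar Jordan domains.

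\begin{remark*}
We do not prove P\'olya's conjecture. The finitely many eigenvalues below $\lambda_0$ remain undecided, and we give no explicit values for $\lambda_0$, $\varepsilon_0$ or $c_n$.

Replacing perimeter by volume in Theorem \ref{removal}, even when $\Omega$ is a cube, would prove the whole Neumann conjecture. Indeed, given a domain $U$, let $K$ be a fixed small closed subcube from which $\asymp r^{-n}$ disjoint copies of $rU$ have been deleted. Apply P\'olya's inequality to $\Omega\setminus K$ at energy $\lambda/r^2$, and Weyl's law to the complement of the subcube. Letting $r\to0$ gives $\sN_U(\lambda)\ge W_U(\lambda)$.
\end{remark*}

\subsection{Domains satisfying the ENP inequality}
The ENP inequality is known for balls, for certain products, and for several kinds of tiling domains, including periodic ones with smooth or polyhedral boundary \cite{HJLW}. It is also known for annuli and spherical shells \cite{DS26,Li26}. General tiling domains satisfy P\'olya's inequality \cite{Pol61,Kel66}, but their ENP inequality was left open in \cite{HJLW}. We supply the missing strictness.

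\begin{proposition}\label{tile}
A bounded Lipschitz domain whose isometric copies tile $\R^n$, $n\ge2$, satisfies the strict P\'olya inequality.
\end{proposition}

Theorem \ref{removal}, Proposition \ref{tile} and the theorem of Tang and Wang give the following.

\begin{corollary}
A bounded Lipschitz domain satisfies the ENP inequality if and only if it satisfies the strict P\'olya inequality. In particular, the ENP inequality holds for every Lipschitz tiling domain and every simply connected planar Lipschitz domain. It continues to hold after any compact set of sufficiently small perimeter is removed.
\end{corollary}

\subsection{Bounds at all energies}
The simplest case of the method gives two inequalities for arbitrary open sets.

\begin{theorem}\label{all}
For every bounded open $\Omega\subset\R^n$ and every $\lambda>0$,
\begin{align}
\sN_\Omega(\lambda)&\ge\frac{4\omega_{n-1}}{(n+1)\omega_n}\,W_\Omega(\lambda),\label{all1}\\
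\sN_\Omega(\lambda)&\ge W_\Omega(\lambda)-C_n\Per(\Omega)\,\lambda^{\frac{n-1}2}.\label{all2}
\end{align}
\end{theorem}

The constant in \eqref{all1} is $\frac8{3\pi}\approx0.849$ for $n=2$ and $\frac34$ for $n=3$. It is of order $n^{-1/2}$ for large $n$. Kr\"oger's constant \cite{Kro92} is $\frac2{n+2}$. Inequality \eqref{all2} removes the logarithm from Courant's lower bound.

\subsection*{Plan of the paper}
We treat one coordinate as time and bound $\sN_\Omega$ from below by a matrix Pr\"ufer angle, a classical tool \cite{Atk64}. Section \ref{pre} does this and proves Theorem \ref{all}. In Section \ref{pfhigh} we prove Theorem \ref{high} by changing the trial functions near the boundary in two ways. One change cancels the error in \eqref{all2}, and the other produces the surplus.

The idea of bounding the count by a unitary phase whose total is exactly the Weyl term comes from \cite{TWD,TWN}. Our first change can be seen as a local, Fourier-side counterpart of their boundary transport. The second is the folding operator of local cosine bases \cite{CM91}. Theorem \ref{removal} is proved in Section \ref{pfremoval}, and Proposition \ref{tile} in Section \ref{pftile}.

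\section{Inequalities for the counting function}\label{pre}

\subsection{A phase inequality for matrix systems}
Let $\sH$ be a complex Hilbert space, and let $\|\cdot\|_1$ denote the trace norm of a form on $\sH$. Let $H$ be a real quantity depending on some variables, among them $X,Y\in\sH$. We write $H\succeq c$ if there are Hermitian trace class forms $\alpha_\pm$ with
\[
H\ge\alpha_+(X+iY)+\alpha_-(X-iY),\qquad \tr(\alpha_++\alpha_-)\ge c.
\]
Such relations can be added. For Hermitian trace class forms $\alpha$ on $\sH$ and $\alpha'$ on $\sH\oplus\sH$, polarization and the Cauchy--Schwarz inequality give
\begin{equation}\label{rules}
\alpha(X)+\alpha(Y)\succeq\tr\alpha,\qquad \re\alpha(X,iY)\succeq0,\qquad \alpha'\succeq-2\|\alpha'\|_1.
\end{equation}

\begin{lemma}\label{prufer}
Let $\dim\sH<\infty$. On $[0,T]$ let
\[
\mathscr L_t=\langle\mathsf A(\dot\phi+\mathsf C\phi),\dot\phi+\mathsf C\phi\rangle-\langle\mathsf B\phi,\phi\rangle,
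\]
where $\mathsf A>0$, $\mathsf B=\mathsf B^*$, and $\mathsf A^{\pm1},\mathsf B,\mathsf C$ are bounded and measurable. Let $\Gamma_t$ be Hermitian and $C^1$, with $\Gamma_0=\Gamma_T=0$. Put $\psi=\mathsf A(\dot\phi+\mathsf C\phi)$ and $X=\phi-\Gamma\psi$, and regard
\[
\widetilde H_t=2\re\langle\psi,\dot\phi\rangle-\mathscr L_t-\langle\dot\Gamma\psi,\psi\rangle
\]
as a form in $(X,\psi)$. There is a bounded measurable function $h$ such that:
\begin{enumerate}
\item $h(t)\ge c$ whenever $\widetilde H_t\succeq c$, with $\psi$ in the role of $Y$;
\item $\int_0^T\mathscr L_t\,dt$ is negative definite on a subspace of $H^1((0,T);\sH)$ of dimension at least $\frac1\pi\int_0^Th\,dt$.
\end{enumerate}
\end{lemma}

\begin{proof}
Solve the matrix system $\dot\Phi=\mathsf A^{-1}\Psi-\mathsf C\Phi$, $\dot\Psi=\mathsf C^*\Psi-\mathsf B\Phi$, with $\Phi(0)=I$ and $\Psi(0)=0$. Put $\mathsf X=\Phi-\Gamma\Psi$ and $Z_\pm=\mathsf X\pm i\Psi$. Since $\Phi^*\Psi$ is Hermitian,
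\[
Z_\pm^*Z_\pm=\mathsf X^*\mathsf X+\Psi^*\Psi=:\mathsf N>0,
\]
so $U=Z_-Z_+^{-1}$ is unitary. The form $v\mapsto\widetilde H_t(\mathsf Xv,\Psi v)$ has matrix $\mathsf H=\Psi^*\dot{\mathsf X}-\mathsf X^*\dot\Psi$. Set $h=\tr(\mathsf N^{-1}\mathsf H)$. Since $Z_\pm\mathsf N^{-1/2}$ are unitary, (1) holds. Moreover,
\[
\tfrac d{dt}\log\det U=\tr\mathsf N^{-1}(Z_-^*\dot Z_--Z_+^*\dot Z_+)=2ih.
\]
Thus $2\int h$ is the increment of $\arg\det U$. It is unchanged when $\Gamma$ is deformed linearly to zero, so assume $\Gamma=0$.

Replace $\mathsf B$ by $\mathsf B-s$. For large $s$ and $t>0$ we have $\Phi^*\Psi>0$, because this is the matrix of $\int_0^t(\mathscr L+s|\phi|^2)$ on solutions. The eigenangles of $U$ then stay in $(-\pi,0)$. Follow the eigenangles of $U(T)$ continuously as $s$ decreases to $0$. Their final values $\theta_j$ sum to $2\int h$. The $j$th angle meets at least $\theta_j/2\pi$ multiples of $2\pi$ while $s>0$. At such an $s$, the number of angles in $2\pi\mathbb Z$ is $\dim\ker\Psi(T)$. This is the multiplicity of $-s$ as an eigenvalue of the form $\int\mathscr L$, and (2) follows.
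\end{proof}

\subsection{Slicing a domain}
Put $d=n-1$ and write $x=(t,y)\in\R\times\R^d$. The section of a set $E$ at time $t$ is $E_t$. We write $\|\cdot\|_E$ for the norm of $L^2(E)$, $E\subset\R^d$, and omit $E$ when $E=\R^d$. Let $D=-i\nabla_y$, let $P$ be the projection onto frequencies $|p|<1$, and set
\[
\kappa(p)=(1-|p|^2)_+^{1/2},\qquad b_E(u,v)=\int_E(u\bar v-\nabla u\cdot\nabla\bar v)\,dy,\qquad b_E(u)=b_E(u,u).
\]
We identify symbols with the corresponding Fourier multipliers.

From now on $\sH$ is the space of functions on $\R^d$ with frequencies in $\{|p|<1\}$ and
\[
\|X\|_\sH^2=(2\pi)^{-d}\int\kappa|\hat X|^2\,dp<\infty.
\]
Since $\int_{|p|<1}\kappa^{-1}<\infty$, the values of $X$, $\nabla X$ and $\kappa X$ at a point are bounded functionals on $\sH$. Integrals of their products over a bounded set $E$ therefore have trace norm at most $C|E|$. In particular,
\begin{equation}\label{weyl}
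\tr b_E=|E|\,(2\pi)^{-d}\int\kappa\,dp=\pi L_{0,n}|E|.
\end{equation}
On $\sH+\mathscr S(\R^d)$ we define $b=b_{\R^d}$ by Plancherel's formula. For bounded $E$ we put $b_{E^c}=b-b_E$.

Let $\Omega\subset(0,T)\times B$, with $B$ a ball, and write $S=\Omega_t$. We use two families of operators.
\begin{itemize}
\item $G_t$ is Hermitian, with kernel in $C_c^\infty((0,T)\times B\times B)$.
\item $F_t$ is uniformly bounded on $L^2(B)$ and on $H^1(B)$, and depends smoothly on $t$ when applied to smooth functions. Its derivative $\dot F_t:H^1(B)\to L^2(B)$ is uniformly bounded.
\end{itemize}
For $X\in\sH$ and $\xi\in L^2(S)$, extended by zero, put $\xi'=F_t^*\xi$ and $u=X+G_t\xi'$. Define $Y\in\sH$ by $\langle Z,Y\rangle_\sH=\langle Z,\xi'\rangle$ for all $Z\in\sH$, so that $\kappa Y=P\xi'$. Finally, set
\begin{equation}\label{Ham}
H_t=\|\xi\|^2-2\re\langle\xi,\dot F_tu\rangle+b_S(F_tu)-\langle\dot G_t\xi',\xi'\rangle.
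\end{equation}

\begin{proposition}\label{slice}
Suppose that $H_t\succeq c(t)$ for a.e.\ $t$, with $c$ integrable. Then
\[
\sN_\Omega(\lambda)\ge\frac1\pi\int_0^Tc(t)\,dt,\qquad\forall\lambda>1.
\]
The same holds if $\sH$ is replaced by $PL^2(\R^d)$, in which case $Y=P\xi'$.
\end{proposition}

\begin{proof}
Put $\epsilon=\lambda-1$ and fix a small $\delta>0$. Restrictions of elements of $\sH$ are dense in $H^1(B)$, because a compactly supported distribution whose Fourier transform vanishes on a ball is zero. Hence there is a $C^1$ path $\Gamma_t$ of Hermitian operators on a fixed finite-dimensional subspace $\sH_0\subset\sH$, with $\Gamma_0=\Gamma_T=0$, such that
\[
\|\Gamma_tY-G_t\xi'\|_{H^1(B)}+\|\dot\Gamma_tY-\dot G_t\xi'\|_B\le\delta\|\xi\|.
\]
Extend $\Gamma_t$ by zero on $\sH_0^\perp$. Let $\sH_N\supset\sH_0$ be increasing finite-dimensional subspaces with dense union, and let $P_N$ be the projections onto them. Apply Lemma \ref{prufer} on $\sH_N$ to
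\[
\mathscr L_t=\lambda^{-1}\|\partial_t(F_t\phi)\|_S^2+N^{-1}\|\dot\phi\|_\sH^2-b_S(F_t\phi).
\]
If $\int\mathscr L<0$, then $w=F_t\phi(t)$ satisfies $\int_\Omega|\nabla w|^2<\lambda\int_\Omega|w|^2$. So $\sN_\Omega(\lambda)\ge\frac1\pi\int h_N$, where $h_N$ is the function given by the lemma.

Put $\xi=\lambda^{-1}1_S\,\partial_t(F_t\phi)$. Then $\psi=P_NY+N^{-1}\dot\phi$, $\phi=X+\Gamma\psi$, and
\[
\widetilde H_t=\lambda\|\xi\|^2+N^{-1}\|\dot\phi\|_\sH^2-2\re\langle\xi,\dot F_t\phi\rangle+b_S(F_t\phi)-\langle\dot\Gamma\psi,\psi\rangle_\sH.
\]
First, $\widetilde H_t\ge-C(\|X\|_{H^1(B)}^2+\|P_0\psi\|_\sH^2)$. Thus $h_N$ is bounded below, uniformly in $N$ and $t$.

Next, put $\Xi=\|\xi\|^2+N^{-1}\|\dot\phi\|_\sH^2$. The map $\xi\mapsto Y$ is compact, so $\|\psi-Y\|_\sH^2\le o(1)\,\Xi$ as $N\to\infty$. Comparison with \eqref{Ham} gives
\[
\widetilde H_t\ge H_t+\min(\epsilon,1)\,\Xi-(C\delta+o(1))\bigl(\Xi+\|X\|_{H^1(B)}^2\bigr).
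\]
If $\alpha_\pm$ are the forms provided by the hypothesis at time $t$, then also
\[
\alpha_\pm(X\pm iY)\ge\alpha_\pm(X\pm i\psi)-o(1)\bigl(|\alpha_\pm|(X\pm i\psi)+\Xi\bigr).
\]
For small $\delta$ and large $N$, the multiples of $\Xi$ are absorbed. Hence $\liminf_Nh_N(t)\ge c(t)-C\delta$. Apply Fatou's lemma and let $\delta\to0$.
\end{proof}

\subsection{A boundary form and the proof of Theorem \ref{all}}
For $X\in\sH$ put $X_\tau=e^{-\tau\kappa}X$, and define the vector-valued Hermitian form
\[
\be_y(X)=-2\re\int_0^\infty\nabla X_\tau(y)\,\overline{\kappa X_\tau(y)}\,d\tau.
\]

\begin{lemma}\label{flux}
The form $\be_y$ is smooth in $y$ in trace norm, $\|\be_y\|_1\le C_n$, $\tr\be_y=0$, and
\begin{equation}\label{div}
|X|^2-|\nabla X|^2-|\kappa X|^2=\dv_y\be_y(X).
\end{equation}
For each $\epsilon>0$ we can write $\be_y=\dv_y\be'_y+\be''_y$, with $\|\be'_y\|_1\le C_\epsilon$ and $\|\be''_y\|_1\le\epsilon$.
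\end{lemma}

\begin{proof}
The functionals $\nabla X_\tau(y)$ and $\kappa X_\tau(y)$ have squared norms at most
\[
C\int_{|p|<1}\kappa^{-1}e^{-2\tau\kappa}\,dp\le\frac C{1+\tau}\qquad\text{and}\qquad C\int\kappa e^{-2\tau\kappa}\,dp\le\frac C{(1+\tau)^3}.
\]
This gives the trace norm bound. Smoothness holds because translations have bounded generators on $\sH$. The trace is the integral of an odd function of $p$, so it vanishes. Since $\kappa^2=1+\Delta$ on $\sH$,
\[
\partial_\tau\bigl(|X_\tau|^2-|\nabla X_\tau|^2-|\kappa X_\tau|^2\bigr)=2\re\dv(\nabla X_\tau\,\overline{\kappa X_\tau}),
\]
and \eqref{div} follows.

In frequency variables the kernel of $\be_y$ is a constant times
\[
\frac{p\,\kappa(q)-q\,\kappa(p)}{\kappa(p)+\kappa(q)}\,e^{i(p-q)\cdot y}.
\]
Multiplying it by $\zeta(p)\zeta(q)$, with $\zeta\in C_c^\infty(\{|p|<1\})$ close to $1$, changes the form by at most $\epsilon$ in trace norm. The new kernel is smooth and vanishes for $p=q$. It is therefore a combination of the $p_j-q_j$ with smooth compactly supported coefficients, which gives the last assertion.
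\end{proof}

Let $S$ be bounded and of finite perimeter, with reduced boundary $\partial^*S$ and outer normal $\nu$. Then \eqref{div} gives
\begin{equation}\label{ext}
b_{S^c}(X)=\|\kappa X\|_{S^c}^2-\int_{\partial^*S}\nu\cdot\be_y(X).
\end{equation}
We shall use the slicing inequality for sets of finite perimeter \cite{AFP}: for every Borel set $E$, the area of $\partial^*\Omega_t\cap E_t$, integrated in $t$, is at most the area of $\partial^*\Omega\cap E$.

\begin{proof}[Proof of Theorem \ref{all}]
Take $F=I$ and $G=0$, so that $H_t=\|\xi\|^2+b_S(X)$. In the space $PL^2$ we have $\|\xi\|^2\ge\|Y\|^2\ge b_S(Y)$. Hence
\[
H_t\succeq|S|\,(2\pi)^{-d}\int_{|p|<1}(1-|p|^2)\,dp=\frac{2\omega_d|S|}{(d+2)(2\pi)^d}.
\]
In the space $\sH$ we have $\|\xi\|^2\ge\|\kappa Y\|^2=b_S(Y)+b_{S^c}(Y)$. By \eqref{rules}, \eqref{weyl} and \eqref{ext},
\[
H_t\succeq\pi L_{0,n}|S|-C_n\Per(S).
\]
Apply Proposition \ref{slice} to $k\Omega$ and let $k^2\uparrow\lambda$.
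\end{proof}

\section{Proof of Theorem \ref{high}}\label{pfhigh}

The loss in \eqref{all2} is the boundary integral in \eqref{ext}. We shall choose $G$ so that $G\xi'\approx iY$ on $S^c$ near most of the boundary. There the exterior term becomes approximately a form in $X+iY$, which causes no loss. Where the boundary is nearly parallel to the $t$-axis, we instead let $F$ reflect the trial functions, which gives a gain.

\subsection{The symbols}
Write $p=(p_1,p')$ and $a=(1-|p'|^2)^{1/2}$. If $d=1$ there is no $p'$, and $a=1$. Let $\langle s\rangle=(1+s^2)^{1/2}$.

\begin{lemma}\label{symb}
For $0<\eta\le\frac14$ there are a real $g\in C_c^\infty(\{|p|>1,\ |p'|<1\})$ and a complex $m\in C_c^\infty(\{|p|<1\})$, with $|m|\le2$, such that:
\begin{enumerate}
\item $(|p|^2-1)g^2\le1-\eta$ and $a\int g^2\,dp_1\le C_n\eta^{-1/2}$;
\item $\int_{|p|<1}|1-m|^2\kappa^{-1}\,dp\le C_n\eta^2$;
\item with $\gamma=g-im/\kappa$, for each $p'$ and $j=0,1$, the operator
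\[
\langle y_1\rangle\,1_{\{y_1<0\}}\,\partial_1^j\gamma(D_1,p')\,1_{\{y_1>0\}}
\]
on $L^2(\R)$ has Hilbert--Schmidt norm at most $\eta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $d=1$. The function $s(p)=\frac12\log\frac{p+1}{p-1}$ is holomorphic off $[-1,1]$, and $|\operatorname{Im}s|<\pi/2$. Put
\[
\gamma_0=-(1-\eta)\,e^{-\eta s^2}\sinh s.
\]
This function is bounded, holomorphic in the lower half-plane, and holomorphic and zero at infinity. So the inverse Fourier transform of its boundary value is supported in $[0,\infty)$. That boundary value is smooth on $\R$ and vanishes to infinite order at $\pm1$.

For $|p|>1$, $s$ is real and $\sinh^2s=(p^2-1)^{-1}$. Thus $\gamma_0$ is real there, and
\[
(p^2-1)\gamma_0^2\le1-\eta,\qquad \int_{|p|>1}\gamma_0^2\,dp\le\int_\R e^{-2\eta s^2}\,ds\le C\eta^{-1/2}.
\]
For $p=\tanh\sigma$ we have $s=\sigma+i\pi/2$. Hence $\gamma_0=-im_0/\kappa$ with $m_0=(1-\eta)e^{-\eta(\sigma+i\pi/2)^2}$. Here $|m_0|\le2$, $|1-m_0|\le C\eta(1+\sigma^2)$ and $\kappa^{-1}dp=d\sigma/\cosh\sigma$. This gives (2) for $m_0$.

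Now take $\gamma=\zeta_1\gamma_0$, where $\zeta_1\in C_c^\infty(\R\setminus\{\pm1\})$ and $0\le\zeta_1\le1$. Then (1) persists, and so does (2) if $\zeta_1$ is close enough to $1$. The squared norm in (3) is at most
\[
\int_{-\infty}^0|y|\langle y\rangle^2\,|\partial^j\check\gamma(y)|^2\,dy.
\]
Since $\check\gamma_0=0$ on $(-\infty,0)$, this is bounded by the squared $\dot H^{1/2}$ and $\dot H^{3/2}$ seminorms of $p^j(1-\zeta_1)\gamma_0$. They can be made arbitrarily small. Near $\pm1$, use the infinite order of vanishing. Near infinity, use a cutoff that is a fixed function of $\log|p|/\log N$; its squared $\dot H^{1/2}$ seminorm is $O(1/\log N)$.

For $d>1$ take $\gamma(p)=\zeta(p')\,a^{-1}(\zeta_1\gamma_0)(p_1/a)$. First choose $\zeta\in C_c^\infty(\{|p'|<1\})$, $0\le\zeta\le1$, so close to $1$ that (2) holds. Then choose $\zeta_1$, using that $a$ is bounded below on $\operatorname{supp}\zeta$.
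\end{proof}

\subsection{A family of cubes}
We rescale by the wave number $k$, and put
\[
\Omega'=k(\Omega\setminus K),\qquad \sA=k^d|\partial\Omega|.
\]
Constants $C$ may depend on $n$ and $\Omega$. For a cube $Q$, $sQ$ denotes the concentric cube dilated by $s$.

\begin{lemma}\label{cubes}
Let $0<\beta<\frac12$. There are $c(n,\beta)>0$ and a direction $e$ for the $t$-axis with the following property. Given small $\delta>0$, and $R\ge1$ and $\rho>0$, there are $k_0,\varepsilon_0>0$ such that, if $k\ge k_0$ and $\Per(K)\le\varepsilon_0$, we can find disjoint cubes $Q$ of side $R$ and half-spaces $\mathbb H_Q$ as follows. The plane $\partial\mathbb H_Q$ bisects $Q$ parallel to a face, its unit normal $\nu_Q$ is not $\pm e$, and:
\begin{enumerate}
\item there are at most $C\sA R^{-d}$ cubes, and at least $c(n,\beta)\sA R^{-d}$ of them satisfy $|\nu_Q\cdot e|\le\beta$;
\item $|((\Omega'\triangle\mathbb H_Q)\cap Q)_t|\le\rho$ for a.e.\ $t$;
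\item $\Per(\Omega')\le2\sA$, and the part of $\partial^*\Omega'$ outside the cores $Q^\circ=(1-3\delta)Q$ has area at most $C\delta\sA$.
\end{enumerate}
\end{lemma}

\begin{proof}
By averaging over the sphere, choose $e$ so that $\nu\ne\pm e$ a.e.\ on $\partial\Omega$, and $|\nu\cdot e|<\beta/2$ on a fraction of $\partial\Omega$ that depends only on $n$ and $\beta$.

By the theorems of Rademacher, Egorov and Whitney, there is a compact $\Sigma\subset\partial\Omega$ with $|\partial\Omega\setminus\Sigma|\le\delta|\partial\Omega|$ and the following properties. It is a finite disjoint union of compact pieces, each lying on a $C^1$ graph of slope at most $\delta$ over some hyperplane. At the points of $\Sigma$, the boundary $\partial\Omega$ is uniformly differentiable and tangent to that graph, and $\nu\ne\pm e$.

Put $r=R/k$ and lay a grid of mesh $(1+C\delta)r$ on each of these hyperplanes. Over each cell meeting the projection of the piece, place a cube of side $r$. Center it on the graph above the center of the cell, and rotate it by $O(\delta)$ so that a face is parallel to the tangent plane. For small $r$ these cubes are disjoint. Each cell carries area between $r^d$ and $2r^d$ of the graph. Within each cube, $\partial\Omega$ lies within $o(r)$ of the bisecting plane, and these planes are uniformly transversal to the slices. After rescaling, this proves the lemma for $K=\emptyset$, with $\rho/2$ in (2).

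Now put $K'=kK$. Differentiating in $t$ the integral over $K'_t$ of a cutoff adapted to $2Q$ gives
\[
\operatorname*{ess\,sup}_t|(K'\cap Q)_t|\le\Per(K';2Q)+CR^{-1}|K'\cap2Q|.
\]
The cubes $2Q$ have bounded overlap and lie within distance $CR$ of $k\,\partial\Omega$. The part of $K'$ in that layer has volume at most $CR\Per(K')$. Indeed, in each Lipschitz chart the vertical lines meet the layer in length at most $CR$, and the lines meeting $K'$ in positive length have measure at most $\Per(K')$. Hence the left side exceeds $\rho/2$ for at most $C\varepsilon_0k^d/\rho$ cubes. Discard these cubes, and take $\varepsilon_0$ to be a small multiple of $\delta\rho R^{-d}|\partial\Omega|$.
\end{proof}

\subsection{The trial operators and an identity}
Two constants $\ell$ and $\beta$, depending only on $n$, will be fixed in Lemma \ref{fold}. Call a cube \emph{parallel} if $|\nu_Q\cdot e|\le\beta$, and \emph{oblique} otherwise. In each cube and at each time, use orthonormal coordinates $y=(y_1,y')$ in which $(\mathbb H_Q)_t=\{y_1>0\}$. Only the origin depends on $t$. Choose $\chi=\chi_Q$ with $0\le\chi\le1$, equal to $1$ on $(1-2\delta)Q$, supported in $(1-\delta)Q$, and with derivatives of order $j$ bounded by $C_j(\delta R)^{-j}$.

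Fix $\eta$, and let $g,m,\gamma$ be the symbols of Lemma \ref{symb} in the coordinates of each cube. Take a radial $\vartheta\in C_c^\infty(\{|p|<1\})$ equal to $1$ near $\operatorname{supp}m$. Summing over the oblique cubes, define
\[
G=\sum\chi\,g\,\chi,\qquad \sM=\vartheta\Bigl(\sum\chi\,\frac m\kappa\,\chi\Bigr)\vartheta\kappa.
\]
The operator $\sM$ is bounded on $\sH$ by a constant $C_\eta$, and it has a Schwartz kernel.

Fix an even $\theta_0\in C_c^\infty(-\frac12,\frac12)$ equal to $\pi/4$ on $[-\frac14,\frac14]$. In a parallel cube let
\[
\sB_Q=\{|y_1|<\ell,\ (t,0,y')\in(1-\delta)Q\},\qquad \theta=\theta_0(y_1/\ell)\,\chi(t,0,y').
\]
For large $R$ the slab $\sB_Q$ lies in $Q$. On it define
\[
Fu=u\cos\theta+u^*\sin\theta,\qquad F^\perp u=-u\sin\theta+u^*\cos\theta,\qquad u^*(y)=u(-y_1,y').
\]
Outside the slabs let $Fu=u$. We write $\sB$ for the section at time $t$ of the union of the slabs.

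We apply Proposition \ref{slice} to $\Omega'$, so $S=\Omega'_t$. Put
\[
f=\kappa Y,\qquad v=G\xi'=G\xi,\qquad z=v-i\sM Y,\qquad Z=(1-\sM)(X-iY).
\]
Let $r=\xi-Ff$ on $S\cup\sB^c$, and $r=0$ elsewhere. In the oblique cubes, $\xi=\xi'=f+r$. Since $\langle\xi,Ff\rangle=\langle\xi',f\rangle=\|f\|^2$,
\[
\|\xi\|^2=b(Y)+\|r\|^2+\|f\|_\sB^2-\|Ff\|_{S\cap\sB}^2.
\]
Expansion gives the algebraic identity
\begin{multline*}
b_{S^c}(X+i\sM Y)=b_{S^c}(X)+b_{S^c}(Y)+2\re b_{S^c}(\sM X,i\sM Y)\\
-b_{S^c}((1-\sM)Y)+2\re b_{S^c}(Z,i\sM Y).
\end{multline*}
Insert these in \eqref{Ham}, using $b_S(X+v)=b(X+v)-b_{S^c}(X+i\sM Y+z)$. As $G$ and $F-I$ act in different cubes, we obtain $H_t=\mathrm I+\mathrm{II}+\mathrm{III}+\mathrm{IV}$, where
\begin{align*}
\mathrm I&=b_S(X)+b_S(Y)-2\re b_{S^c}(\sM X,i\sM Y),\\
\mathrm{II}&=\|r\|^2+b(v)+2\re b(X,v)-\langle\dot G\xi,\xi\rangle-2\re\langle r,\dot FX\rangle_S+2\|\dot FX\|^2,\\
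\mathrm{III}&=-2\re b_{S^c}(Z,v)-2\re b_{S^c}(\sM X+iY,z)-b_{S^c}(z),\\
\mathrm{IV}&=b_{S^c}((1-\sM)Y)+\|f\|_\sB^2-\|Ff\|_{S\cap\sB}^2+b_S(FX)-b_S(X)\\
&\qquad-2\re\langle Ff,\dot FX\rangle_S-2\|\dot FX\|^2.
\end{align*}
By \eqref{rules} and \eqref{weyl},
\begin{equation}\label{I}
\mathrm I\succeq\pi L_{0,n}|S|.
\end{equation}

In the rest of this section, $o(1)$ denotes a number that tends to zero when first $\rho\to0$, then $R\to\infty$, and then $\delta\to0$, with $\eta$ fixed. It is uniform in $k\ge k_0$ and in $K$. We write $\sO(s)$ for a nonnegative form in $(X,Y)$ whose trace, integrated in $t$, is at most $s\sA$. By \eqref{rules}, subtracting it lowers the final bound by at most $2s\sA$.

We use two standard consequences of Taylor's formula for the cutoffs. The commutator of $\chi$ with a $C_c^\infty$ multiplier has kernel $O(R^{-1}\langle y-\tilde y\rangle^{-N})$. If such a multiplier and a second smooth multiplier, constant near infinity, have disjoint supports, then their composition with $\chi$ or $\dot\chi$ in between has kernel
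\[
O\bigl(R^{-N}\langle y-\tilde y\rangle^{-N}\langle\dist((t,y),Q)\rangle^{-N}\bigr).
\]
Both bounds hold for every $N$ and for all derivatives, with constants depending on $\eta$ and $\delta$. We have $|\xi|\le|r|+|Ff|$, and the cubes have total volume at most $CR\sA$. So the terms containing an operator of the second kind, summed over the cubes, are bounded by $o(1)\|r\|^2+\sO(o(1))$. We call such terms \emph{negligible}. Up to negligible terms,
\begin{equation}\label{negl}
b(X,v)=0,\qquad g\chi f=g\dot\chi f=0,\qquad v=\sum\chi g\chi r,\qquad z=\sum\chi\gamma\chi\xi.
\end{equation}

\subsection{The oblique cubes}

\begin{lemma}\label{oblique}
For small $\eta$, we have $\mathrm{II}+\mathrm{III}\ge-\sO(C\eta^{1/2}+o(1))$.
\end{lemma}

\begin{proof}
\emph{The term $\mathrm{II}$.} Commuting $\chi$ with the multipliers and using Lemma \ref{symb}(1), we get
\[
-b(\chi g\chi r)\le(1-\eta+o(1))\|r\|_{Q_t}^2.
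\]
These functions have disjoint supports for different cubes. The operator $\dot G$ has norm $o(1)$, and it is negligible on $f$. The last two terms of $\mathrm{II}$ sum to at least $-\frac12\|r\|_\sB^2$. By \eqref{negl},
\begin{equation}\label{II}
\mathrm{II}\ge\tfrac\eta2\|r\|^2-\sO(o(1)).
\end{equation}

\emph{The first term of $\mathrm{III}$.} Up to negligible terms,
\[
2|b_{S^c}(Z,v)|\le\tfrac\eta8\|r\|^2+\tfrac8\eta\sum\|T_QZ\|^2,\qquad T_QZ=\chi g\chi\bigl[1_{S^c}Z+\dv(1_{S^c}\nabla Z)\bigr].
\]
We estimate the trace of $\sum\|T_QZ\|^2$. By Lemma \ref{cubes}(2), replacing $S^c$ by $\{y_1<0\}$ in $T_Q$ costs $\sO(o(1))$. After this replacement, the functional $Z\mapsto T_QZ(y)$ has norm $O(\langle y_1\rangle^{-N}+R^{-N})$. To see this, replace the indicator by its value at $y$, and note that $g\chi(1+\Delta)Z$ is negligible. Hence the points outside the cores contribute $\sO(o(1))$.

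At a point of a core we may replace $\chi$ by $1$ and $\sM$ by $m$, with error $O(R^{-N})$. Integrate the squared norm of the resulting functional over $y_1\in\R$. By Plancherel's formula, the result is at most
\[
C\int_{|p|<1}\frac{|1-m(p)|^2}{\kappa(p)}\int g(q_1,p')^2\,\Bigl|\frac{a^2-p_1q_1}{p_1-q_1}\Bigr|^2\,dq_1\,dp.
\]
For $|p_1|<a<|q_1|$ the last quotient has modulus at most $a$, because
\[
a^2(p_1-q_1)^2-(a^2-p_1q_1)^2=(a^2-p_1^2)(q_1^2-a^2).
\]
By Lemma \ref{symb}(1) and (2), the integral is at most $C\eta^{3/2}$. For any $w\ge0$ we have $\int_Qw(y_1)\,dx\le R^d\int_\R w$. Thus
\begin{equation}\label{IIIa}
2|b_{S^c}(Z,v)|\le(\tfrac\eta8+o(1))\|r\|^2+\sO(C\eta^{1/2}+o(1)).
\end{equation}

\emph{The other terms of $\mathrm{III}$.} Put $\phi=\sM X+iY$. By \eqref{negl} and the Cauchy--Schwarz inequality, these terms are bounded, up to negligible ones, by
\[
\eta\sum\int_{Q_t}\langle y_1\rangle^{-2}(|\phi|^2+|\nabla\phi|^2)+\frac2\eta\sum\int_{S^c}\langle y_1\rangle^2\bigl(|\chi\gamma\chi\xi|^2+|\nabla(\chi\gamma\chi\xi)|^2\bigr).
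\]
The first sum is $\sO(C\eta+o(1))$, since $\sM$ acts as $m$ in the cores and $|m|\le2$. In the second, write $\xi=1_S(f+r)$. Replacing $S$ by $\{y_1>0\}$ in both places changes the operator acting on $f+r$ by $o(1)$ in Hilbert--Schmidt norm, because $\rho\to0$ first. After this replacement, Lemma \ref{symb}(3) bounds its operator norm by $C\eta^2$. It also bounds its squared Hilbert--Schmidt norm, integrated in $t$, by $C\eta^4R^d$. Use the former bound for $r$, and the latter for $f$, noting that $\|f\|\le\|Y\|_\sH$. The second sum is then at most $(C\eta^3+o(1))\|r\|^2+\sO(C\eta^3+o(1))$.

For small $\eta$, all multiples of $\|r\|^2$ are absorbed by \eqref{II}.
\end{proof}

\subsection{The parallel cubes}
Apply \eqref{ext} to the first term of $\mathrm{IV}$. The form $\be_y((1-\sM)\,\cdot\,)$ always has trace norm at most $C_\eta$. So by Lemma \ref{cubes}(3), the part of $\partial^*S$ outside the cores contributes $\sO(o(1))$.

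Translate a point $y$ to the origin and let $R\to\infty$. If $y$ is in an oblique core, then $\sM$ and $\sM^*$ converge strongly to $m$ and $\bar m$. If $y$ is in the support of the cutoff of a parallel cube, they converge strongly to $0$. Both limits are uniform in $y$. Since $\be_0$ is trace class, the forms converge in trace norm to $\be_0((1-m)\,\cdot\,)$ and to $\be_0$, respectively. By Lemma \ref{symb}(2), and again because $\be_0$ is trace class,
\[
\varepsilon(\eta):=\|\be_0((1-m)\,\cdot\,)\|_1\to0\qquad\text{as }\eta\to0.
\]
Of $\|\kappa(1-\sM)Y\|_{S^c}^2$ we keep only the part over $\sB$, where $\kappa\sM Y$ is negligible. This gives
\begin{equation}\label{IV}
\mathrm{IV}\ge\sum_{Q\text{ parallel}}\Phi_Q-\sO(C\varepsilon(\eta)+o(1)).
\end{equation}
Here, with $\sB$ now denoting the section of $\sB_Q$,
\begin{multline*}
\Phi_Q=\|f\|_\sB^2+\|f\|_{S^c\cap\sB}^2-\|Ff\|_{S\cap\sB}^2-\int_{\partial^*S}\chi\,\nu\cdot\be_y(Y)\\
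+b_{S\cap\sB}(FX)-b_{S\cap\sB}(X)-2\re\langle Ff,\dot FX\rangle_{S\cap\sB}-2\|\dot FX\|_\sB^2.
\end{multline*}

\begin{lemma}\label{fold}
One can choose $\ell$, $\beta$ and $c_0>0$, depending only on $n$, so that $\Phi_Q\succeq c_Q(t)$ with $\int c_Q\,dt\ge(c_0/4-o(1))R^d$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a half-space.} The boundary integral equals $\int_S\dv(\chi\be_y)$. So every term of $\Phi_Q$ is the integral of a form of bounded trace norm. By Lemma \ref{cubes}(2), we may replace $S$ by $\{y_1>0\}$ at total cost $o(1)R^d$. At the same cost we may keep only the columns over
\[
J_t=\{y':(t,0,y')\in Q^\circ\},
\]
where $\theta=\theta_0(y_1/\ell)$. We may also ignore terms located within distance $\ell$ of $\partial J_t$. Below, traces are taken per unit measure of $J_t$, and \emph{small} means tending to zero as $\ell\to\infty$. Note that $\int|J_t|\,dt\ge R^d/2$.

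The origin of the coordinates moves with speed at most $2\beta$. So the two terms containing $\dot F$ have trace norm at most $C_n\ell\beta$. Write $\sB_\pm=\sB\cap\{\pm y_1>0\}$, and let $\be^1$ be the first component of $\be$. What remains is $B(X)+A(Y)$, where
\begin{align*}
B(X)&=b_{\sB_+}(FX)-b_{\sB_+}(X),\\
A(Y)&=\|f\|_\sB^2+\|f\|_{\sB_-}^2-\|Ff\|_{\sB_+}^2+\int_{y_1=0}\be^1_y(Y).
\end{align*}
Define $\Delta$ by
\begin{equation}\label{B}
B(Y)=\Delta(Y)+\|Ff\|_{\sB_+}^2-\|f\|_{\sB_+}^2+\int_{y_1=0}\be^1_y(Y).
\end{equation}
Since $\|f\|_\sB^2=\|Ff\|_{\sB_+}^2+\|F^\perp f\|_{\sB_+}^2$, we have
\begin{equation}\label{AB}
A(Y)-B(Y)=2\|F^\perp f\|_{\sB_+}^2-\Delta(Y).
\end{equation}

\emph{Step 2: the form $\Delta$.} Put $\Lambda Y=\cos\theta\,\partial_1Y+\sin\theta\,\partial_1(Y^*)$, so that $\partial_1(FY)=\Lambda Y+\theta'F^\perp Y$. Let $w=\cos^2\theta$ for $y_1>0$ and $w=\sin^2\theta$ for $y_1<0$, and let $\tilde w=\sin\theta\cos\theta$. Both are smooth functions of $y_1/\ell$. Expand $B$, use the polarized form of \eqref{div}, and integrate by parts. This gives
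\[
\Delta(Y)=-\int_\sB\bigl(w'\,\be^1_y(Y)+\tilde w'\re\be^1_y(Y,Y^*)\bigr)-\|\theta'F^\perp Y\|_{\sB_+}^2-\Theta(Y),
\]
where
\[
\Theta(Y)=2\re\int_{\sB_+}\theta'\,F^\perp Y\,\overline{\Lambda Y}.
\]
The first integral has small trace norm. Indeed, split $\be$ as in Lemma \ref{flux} and integrate the divergence by parts; the derivatives $w',\tilde w'$ are bounded in $L^1(dy_1)$, while $w'',\tilde w''$ are $O(1/\ell)$ there. The second term has trace $O(1/\ell)$.

To bound $\Theta$, choose a radial $\zeta\in C_c^\infty(\{|p|<1\})$ with $0\le\kappa\zeta\le1$ and $\kappa\zeta$ close to $1$. Replace $F^\perp Y$ by $F^\perp\zeta f$. Since $\theta'$ is bounded in $L^1(dy_1)$, the error is as small in trace norm as we wish, uniformly in $\ell$. In $\sB_+$ the support of $\theta'$ has $\ell/4\le y_1\le\ell/2$. There, as pointwise functionals,
\[
F^\perp\zeta f=\zeta(D)\bigl(1_{\sB_+}F^\perp f\bigr)+O_\zeta(1/\ell).
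\]
By the Cauchy--Schwarz inequality, the main part of $\Theta$ is at most
\[
\|F^\perp f\|_{\sB_+}^2+\|\zeta\|_\infty^2\|\theta'\Lambda Y\|_{\sB_+}^2,
\]
and the last term has trace $O_\zeta(1/\ell)$. So $|\Theta|$ is at most $\|F^\perp f\|_{\sB_+}^2$ plus a nonnegative form of small trace. By \eqref{AB}, $A-B$ is bounded below by a form of small trace norm.

\emph{Step 3: the trace of $B$.} Let $j$ be the inverse Fourier transform of $\kappa^{-1}1_{\{|p|<1\}}$. The trace of $F^\perp Y(y)\overline{\Lambda Y(y)}$ is a bounded combination of $\partial_1j(0)=0$ and $\partial_1j(2y_1,0)$. The latter tends to zero as $y_1\to\infty$. Hence $\tr\Theta$, and with it $\tr\Delta$, is small. Since $\tr\be_y=0$, \eqref{B} shows that $\tr B$ differs by a small amount from
\[
\int_0^\infty\sin(2\theta)\,\check\kappa(2y_1,0)\,dy_1.
\]
As $\ell\to\infty$, this converges to
\[
c_0:=\frac14(2\pi)^{1-d}\int\kappa(0,p')\,dp'>0,
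\]
with $c_0=\frac14$ when $d=1$.

Now write $B(X)+A(Y)=B(X)+B(Y)+(A-B)(Y)$. By \eqref{rules}, this is $\succeq\frac34c_0|J_t|$ for large $\ell$. Fix such an $\ell$, and then choose $\beta$ so that the terms containing $\dot F$ cost at most $\frac14c_0|J_t|$.
\end{proof}

\subsection{Conclusion of the proof}
Combine \eqref{I}, \eqref{IV}, Lemmas \ref{oblique} and \ref{fold}, and Lemma \ref{cubes}(1). We obtain $H_t\succeq c(t)$ with
\[
\int c(t)\,dt\ge\pi L_{0,n}|\Omega'|+\Bigl(\tfrac14c_0\,c(n,\beta)-C\eta^{1/2}-C\varepsilon(\eta)-o(1)\Bigr)\sA.
\]
Choose $\eta$, $\delta$, $R$ and $\rho$, in this order, so that the bracket is at least $\frac18c_0\,c(n,\beta)=:\pi c_n$. Lemma \ref{cubes} then provides $k_0$ and $\varepsilon_0$. By Proposition \ref{slice} and scaling,
\[
\sN_{\Omega\setminus K}(\lambda)\ge L_{0,n}|\Omega\setminus K|\,k^n+c_n|\partial\Omega|\,k^{n-1}\qquad\text{whenever }\lambda>k^2\ge k_0^2.
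\]
Letting $k^2\uparrow\lambda$ proves Theorem \ref{high}, with $\lambda_0=k_0^2$. \qed

\section{Proof of Theorem \ref{removal}}\label{pfremoval}

Theorem \ref{high} covers $\lambda>\lambda_0$. Below $\lambda_0$ we follow \cite[Section 3]{HJLW}, with absolute continuity in place of their $L^\infty$ bound.

The function $\sN_\Omega$ is a left-continuous step function. So the strict P\'olya inequality gives
\[
\sigma:=\inf_{0<\lambda\le\lambda_0}\bigl(\sN_\Omega(\lambda)-W_\Omega(\lambda)\bigr)>0.
\]
Choose $\delta\in(0,1)$ with $W_\Omega(\lambda_0)-W_\Omega((1-\delta)\lambda_0)\le\sigma/2$. The span $V$ of the eigenfunctions with eigenvalue below $\lambda_0$ is finite-dimensional. Hence $\int_K|u|^2\le\delta\int_\Omega|u|^2$ for all $u\in V$, once $|K|$ is small. By the isoperimetric inequality, this holds after decreasing $\varepsilon_0$.

Restriction to $\Omega\setminus K$ then increases Rayleigh quotients on $V$ by at most the factor $(1-\delta)^{-1}$. For $0<\lambda\le\lambda_0$ we get
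\[
\sN_{\Omega\setminus K}(\lambda)\ge\sN_\Omega((1-\delta)\lambda)\ge W_\Omega(\lambda)+\frac\sigma2\ge W_{\Omega\setminus K}(\lambda)+\frac\sigma2.
\]
The ENP inequality follows, with $C_1=\min\bigl(c_n|\partial\Omega|,\frac\sigma2\lambda_0^{-\frac{n-1}2}\bigr)$ and $C_2=C_1\lambda_0^{\frac{n-1}2}$. \qed

\section{Tiling domains: proof of Proposition \ref{tile}}\label{pftile}

We refine Kellner's argument \cite{Kel66}. After scaling, suppose for contradiction that $\sN_\Omega(1)\le L_{0,n}|\Omega|$. Let $E$ be the Neumann eigenspace for the eigenvalue $1$, possibly $\{0\}$. Let $E_j$ be its copy on the tile $\Omega_j$. The constants $c,C$ depend only on $\Omega$.

Let $0<\delta<1$ and let $L$ be large. Consider the span of the Dirichlet eigenfunctions of $(0,L)^n$ with eigenvalue below $1+\delta$, extended by zero. Let $\mathcal U$ consist of those elements that are orthogonal, on every tile, to all Neumann eigenfunctions with eigenvalue below $1$. At most $(L+C)^n/|\Omega|$ tiles meet the cube. So $\dim\mathcal U\ge c\delta L^n$ for large $L$. For $u\in\mathcal U$,
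\begin{equation}\label{near}
0\le c\sum_j\dist_{L^2(\Omega_j)}(u,E_j)^2\le\int(|\nabla u|^2-|u|^2)\le\delta\|u\|^2.
\end{equation}
For $a>1$ write $u=u^\flat+u^\sharp$, where $u^\flat$ collects the Dirichlet eigenvalues below $1-a\delta$. The nonnegativity in \eqref{near} gives $\|u^\flat\|^2\le\|u\|^2/a$.

Assume $0\in\Omega$. Let $\mathcal P$ be the Hilbert space of functions with frequencies in $\{|p|\le2\}$ and
\[
\|u\|_{\mathcal P}^2=\int\langle x\rangle^{-n-1}|u|^2\,dx<\infty.
\]
Restriction to a bounded open set is compact and injective on $\mathcal P$. Thus $\mathcal P_0=\{u\in\mathcal P:u|_\Omega\in E\}$ has dimension at most $\dim E$. By Ehrling's compactness lemma on $\mathcal P/\mathcal P_0$, for each ball $B=B(0,\varrho)\supset\Omega$,
\begin{equation}\label{ehr}
\dist_{L^2(B)}(u,\mathcal P_0)^2\le C_\varrho\dist_{L^2(\Omega)}(u,E)^2+\|u\|_{\mathcal P}^2.
\end{equation}

Transport $B$ and $\mathcal P_0$ to each tile, and keep the balls $B_j$ that lie in the cube. Let $\Pi_j$ be the projection in $L^2(B_j)$ onto the copy of $\mathcal P_0$. Apply \eqref{ehr} to the odd periodic extensions of an orthonormal basis $(u_i)$ of $\mathcal U$. The transported weights have bounded sum, and no point lies in more than $C\varrho^n$ balls. So \eqref{near} gives
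\begin{equation}\label{sum}
\sum_{i,j}\|u_i\|_{L^2(B_j)}^2\le2\sum_{i,j}\|\Pi_ju_i^\sharp\|^2+\bigl(C\varrho^n/a+C_\varrho\delta+C\bigr)\dim\mathcal U.
\end{equation}

We have $\sum_i|u_i(x)|^2\le C$ everywhere. For large $\varrho$, every point at distance at least $3\varrho$ from the boundary of the cube lies in at least $c\varrho^n$ balls. So the left side of \eqref{sum} is at least $c\varrho^n\dim\mathcal U$ for large $L$.

Now let $w$ be a combination of Dirichlet eigenfunctions with eigenvalues in $[1-a\delta,1+\delta)$. For large $L$,
\[
\|w\|_{L^2(B_j)}^2\le Ca\delta\varrho\,\|w\|^2.
\]
This follows from Schur's test in frequency. The Fourier transform of a smooth cutoff adapted to $B_j$ is $O(\varrho^n\langle\varrho p\rangle^{-N})$, and its integral over a shell of radius about $1$ and thickness $Ca\delta$ is $O(a\delta\varrho)$. Since $\Pi_j$ has rank at most $\dim E$, it follows that
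\[
\sum_{i,j}\|\Pi_ju_i^\sharp\|^2\le Ca\delta\varrho L^n\le Ca\varrho\dim\mathcal U.
\]
Therefore \eqref{sum} yields
\[
c\varrho^n\le Ca\varrho+C\varrho^n/a+C_\varrho\delta+C.
\]
Choose $a$ large, then $\varrho$ large, then $\delta$ small, and finally $L$ large. Since $n\ge2$, this is a contradiction. \qed

\end{document}
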